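\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{kicktheorem}{Kick Rigidity Theorem}
\newtheorem*{standardtheorem}{Standard Map Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{Kicked rotors and the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A kicked rotor is an area preserving map of the torus defined by a periodic function, its \emph{kick}. We consider kicks that are large multiples of a trigonometric polynomial of degree $d$ with $2d$ critical points, and prove that among kicks of degree at most $d$ they are determined, up to elementary symmetries, by the topological conjugacy class of the rotor. As an application, we show that for every large $k$, the standard maps with parameters $k$ and $l$ are topologically conjugate only if $l=\pm k$.
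\end{abstract}

\section{Introduction}

Let $K\colon\R\to\R$ be a smooth function of period one, and let
\[ f_K(x,y)=(x+y+K(x),\ y+K(x)) \]
be the \emph{kicked rotor} on $\T^2=\R^2/\Z^2$ with \emph{kick} $K$. The kick $k\sin 2\pi x$ gives the standard map of Chirikov \cite{Ch}. Duarte \cite{Du} proved that for large $k$ the standard map has a thick hyperbolic set with persistent tangencies, and that homoclinic bifurcations occur at a dense set of large parameters; see also \cite{Go,MMP}. Palis \cite{Pa} showed that a tangency between invariant manifolds of periodic points carries a real-valued invariant of topological conjugacy. Diffeomorphisms with infinitely many such moduli were studied by Gonchenko, Shilnikov and Turaev \cite{GST} and by Hazard, Martens and Tresser \cite{HMT}.

These results suggest that the topological type of $f_K$ changes constantly with $K$, but they do not decide whether two given rotors are conjugate. The invariant of Palis requires a tangency between periodic orbits, which a given map need not have. A bifurcation between two parameters does not prevent a topological type from recurring, and a conjugacy need not be close to the identity.

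There are three elementary ways to change the kick without changing the conjugacy class: adding an integer, translating, and reflecting. That is, if
\begin{equation}\label{E:elementary}
G(x)=m+\epsilon K(\epsilon(x-c)),\qquad m\in\Z,\quad c\in\R,\quad \epsilon=\pm1,
\end{equation}
then the affine map $(x,y)\mapsto(\epsilon x+c,\epsilon y)$ conjugates $f_K$ to $f_G$. Our main theorem says that, for a class of strong kicks, there are no other coincidences.

A real trigonometric polynomial $g$ of degree $d\geq1$ is \emph{maximal} if it has $2d$ distinct critical points in $\R/\Z$. This is an open condition on the coefficients. For $\beta>0$, let $\Lambda_\beta$ be the set of points whose $f_{kg}$--orbit has first coordinate always at distance at least $\beta$ from the critical points of $g$. For large $k$ this is a hyperbolic set that comes within $O(\beta)$ of every point of the torus.

\begin{kicktheorem}
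Let $g$ be a maximal trigonometric polynomial of degree $d$ and let $\beta>0$. There is $k_0$ such that the following holds for every $k\geq k_0$, with $K=kg$. If $G$ is a trigonometric polynomial of degree at most $d$ and a homeomorphism $h$ of $\T^2$ satisfies $hf_K=f_Gh$, then $G$ is given by \eqref{E:elementary}. Moreover, on $\Lambda_\beta$ the map $h$ is a power of $f_K$ followed by $(x,y)\mapsto(\epsilon x+c,\epsilon y)$, for some such $\epsilon$ and $c$.
\end{kicktheorem}

We emphasize that no large parameter is excluded, that $G$ is not assumed to be close to $K$, and that $h$ is only assumed to be a homeomorphism. The restriction of $f_K$ to $\Lambda_\beta$ is structurally stable, so the rigidity must come from orbits that leave this set.

\subsection{The standard family}

Write $s_k$ for the standard map with kick $k\sin2\pi x$. Since $\sin2\pi x$ is maximal of degree one, the theorem gives the topological classification of the standard family at large parameters.

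\begin{standardtheorem}
There is $k_0$ such that for all $k\geq k_0$ and all $l\in\R$, the maps $s_k$ and $s_l$ are topologically conjugate if and only if $l=\pm k$.
\end{standardtheorem}

To our knowledge this was not known, even with $k$ and $l$ both large. The theorem leaves a bounded range of parameters untreated; see \S\ref{S:questions}.

\subsection{Outline}

We view a lifted orbit as a sequence $x=(x_n)$ of real numbers whose second difference is $K(x_n)$. After a normalization, the conjugacy sends $x$ to an orbit $\hat x$ of the second map at bounded distance from $x$, although we have no control on the bound. The proof improves this correspondence in stages until it is the identity on $\Lambda_\beta$.

The first observation is that if two orbits diverge at both ends and one lies above the other, then the same is true of their images. This follows from a winding number argument; see \S\ref{S:order}. Fixed points lift to parabolas, and comparing parabolas shows that the critical values of $G$ and $K$ agree to within one. A maximal polynomial is determined by its critical values, so after a translation $\delta=G-K$ is bounded independently of $k$; see \S\ref{S:fixed}.

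Next we use parabolas, and orbits that resemble them at all times but one, as barriers. In \S\ref{S:locating} they trap $\hat x$ close to $x$ whenever $x$ approaches the critical points at most once. We apply this to orbits of tangency, which we construct in \S\ref{S:tangencies} at each critical point $p$ and for every large $k$. Such an orbit cannot survive a change in the kick that moves the critical value in the wrong direction. Using the conjugacy in both directions, we find that $\delta(p)$ is much smaller than $\delta$ itself. Since this holds at all $2d$ critical points, $\delta$ must vanish.

\medskip

Notation and elementary facts are collected in \S\ref{S:prelim}. The steps above occupy \S\ref{S:order and fixed}--\S\ref{S:tangencies} and are assembled in \S\ref{S:proof}. We return to the standard map in \S\ref{S:standard}.

\section{Preliminaries}\label{S:prelim}

Fix $g$ and $\beta$. Let $p_j$, $j\in\Z$, be the critical points of $g$ in $\R$ in increasing order, with $p_j$ a local maximum for even $j$. We call the intervals $[p_j,p_{j+1}]$ \emph{laps}, and for $\rho>0$ we set
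\[ \Omega_\rho=\{x\in\R \mid |x-p_j|\geq\rho \text{ for all } j\}. \]
Decreasing $\beta$ only strengthens the theorem, so we assume that $\beta\leq1/(100d)$ and that $\Omega_\beta$ meets every lap.

Throughout, $k$ is sufficiently large. The positive constants $c,C$ in estimates, and those implicit in $O(\cdot)$, depend only on $g$ and $\beta$ unless we say otherwise. We write $\|\cdot\|$ for the $C^2$ norm.

\subsection{Orbits}

In the coordinates $(u,v)=(x,x-y)$, the rotor lifts to
\[ F_K(u,v)=(2u-v+K(u),\ u). \]
An orbit of $F_K$ is a sequence of points $(x_n,x_{n-1})$, $n\in\Z$, with
\[ \Delta x_n:=x_{n+1}-2x_n+x_{n-1}=K(x_n). \]
We call such a sequence $x$ a \emph{$K$--orbit}. Reversing time, or adding an \emph{integer affine sequence} $i+jn$ with $i,j\in\Z$, takes $K$--orbits to $K$--orbits.

Let $Z_K=\{\alpha\in\R\mid K(\alpha)\in\Z\}$. For $\alpha\in Z_K$, the \emph{parabola}
\[ q^\alpha_n=\alpha+K(\alpha)\,\frac{n(n+1)}2 \]
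is a $K$--orbit that projects to a fixed point of $f_K$. Every fixed point arises in this way.

\subsection{Critical values}

Let $V$ be the space of real trigonometric polynomials of degree at most $d$. A nonzero element of $V$ has at most $2d$ zeros in $\R/\Z$, counted with multiplicity. In particular, the critical points of a maximal polynomial are nondegenerate.

Let $W=\{\varphi\in V\mid \varphi'(p_0)=0\}$, which has dimension $2d$, and let $\mathcal P\subset W$ be the open set of maximal polynomials with a local maximum at $p_0$. For $\varphi\in\mathcal P$, let $v(\varphi)\in\R^{2d}$ list the critical values in order, starting at $p_0$. This vector lies in the convex open set
\[ \mathcal A=\{v\mid(-1)^j(v_j-v_{j+1})>0 \text{ for all } j\in\Z/2d\Z\}. \]
The next lemma is the trigonometric form of a theorem of Davis \cite{Da}; see Arnold \cite{Ar}. We include the short proof.

\begin{lemma}\label{L:values}
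The map $v\colon\mathcal P\to\mathcal A$ is a diffeomorphism. Moreover, $\|\delta\|\leq C\max_j|\delta(p_j)|$ for all $\delta\in W$.
\end{lemma}

\begin{proof}
The derivative of $v$ at $\varphi$ evaluates $\delta\in W$ at the critical points of $\varphi$. If these values vanish, then $\delta$ is a multiple of $\varphi'$. Since $\delta'(p_0)=0$ and $\varphi''(p_0)\neq0$, we get $\delta=0$. Thus $v$ is a local diffeomorphism, and the case $\varphi=g$ gives the inequality.

If $v(\varphi_i)$ converges in $\mathcal A$, then the $\varphi_i$ are bounded, and along a subsequence they and their critical points converge. Consecutive limiting values are distinct, so the limiting critical points are distinct and the limit lies in $\mathcal P$. Hence $v$ is proper, and so it is a covering map.

Finally, suppose $v(\varphi)=(1,-1,\dots,1,-1)$. Then $(\varphi')^2$ and $1-\varphi^2$ have degree at most $2d$ and share $2d$ double zeros, so they are proportional. This forces $\varphi(x)=\cos2\pi d(x-p_0)$. The covering therefore has one sheet.
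\end{proof}

\subsection{Normalizing a conjugacy}\label{S:normalizing}

Suppose $hf_K=f_Gh$. In the coordinates $(u,v)$, both rotors act on homology by $A(u,v)=(2u-v,u)$, whose centralizer in $\mathrm{GL}_2(\Z)$ is $\{\pm A^j\}$. We precompose $h$ with a power of $f_K$. If necessary we also postcompose it with $-\mathrm{id}$, replacing $G(x)$ by $-G(-x)$. After this, $h$ acts trivially on homology.

A lift $H$ of $h$ now commutes with integer translations and satisfies $HF_K=F_GH+(a,b)$ for some $a,b\in\Z$. Replacing $H$ by $H+(b,0)$ changes $(a,b)$ to $(a-b,0)$. Adding $a-b$ to $G$, we arrive at
\[ HF_K=F_GH,\qquad H-\mathrm{id}\ \text{ is $\Z^2$--periodic}. \]
We assume this from now on. These properties persist if we replace $H$ by $H-(t,t)$ and $G$ by $G(\cdot+t)$, for any $t\in\R$.

The formula $(\hat x_n,\hat x_{n-1})=H(x_n,x_{n-1})$ defines a bijection $x\mapsto\hat x$ from $K$--orbits to $G$--orbits. It commutes with adding integer affine sequences, and $\hat x-x$ is bounded. We say that $x$ \emph{moves by at most $b$} if $|\hat x_n-x_n|\leq b$ for all $n$.

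\section{Order and fixed points}\label{S:order and fixed}

In this section we show that the correspondence of orbits preserves a partial order, and we deduce that $G$ is close to $K$.

\subsection{The order on orbits}\label{S:order}

The relation between crossings of orbits of a twist map and their winding in the plane is classical; see Angenent \cite{An} and Ghrist, van den Berg and Vandervorst \cite{GVV}. We need it for orbits that diverge.

\begin{lemma}[Order]\label{L:order}
Let $x,z$ be $K$--orbits with $z_n-x_n\to+\infty$ as $n\to\pm\infty$. Then $z_n>x_n$ for all $n$ if and only if $\hat z_n>\hat x_n$ for all $n$.
\end{lemma}

\begin{proof}
Consider the connected space of pairs $(P,Q)$ of distinct points of $\R^2$. If $P-Q=(a,b)$, then $F_KP-F_KQ=(sa-b,a)$, where $s$ is a continuous function of the pair. This vector is obtained from $P-Q$ by rotating through $\pi/2$ and then applying a horizontal shear. Let $\omega_K(P,Q)$ be $\pi/2$ plus the angle, in $(-\pi,\pi)$, through which the shear turns it. Define $\omega_G$ in the same way. Both functions are continuous.

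Since $H-\mathrm{id}$ is bounded, the angle from $P-Q$ to $HP-HQ$ tends to zero uniformly as $|P-Q|\to\infty$. The space of pairs deformation retracts onto $\{|P-Q|\geq R\}$ for every $R>0$. Hence this angle has a continuous real lift $\omega_H$ that tends to zero as $|P-Q|\to\infty$. We claim that
\begin{equation}\label{E:cocycle}
\omega_K(P,Q)+\omega_H(F_KP,F_KQ)=\omega_H(P,Q)+\omega_G(HP,HQ).
\end{equation}
The two sides agree modulo $2\pi$, so their difference is constant. All four terms tend to zero when $P-Q=(T,T)$ and $T\to\infty$, which proves the claim.

Now set $P_n=(z_n,z_{n-1})$ and $Q_n=(x_n,x_{n-1})$. Choose arguments $\theta_n$ of $P_n-Q_n$ with $\theta_{n+1}=\theta_n+\omega_K(P_n,Q_n)$. A horizontal shear fixes horizontal vectors and preserves the upper and lower half planes, so
\begin{equation}\label{E:floor}
\lfloor\theta_{n+1}/\pi\rfloor=\lfloor\theta_n/\pi+1/2\rfloor.
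\end{equation}
By \eqref{E:cocycle}, the numbers $\hat\theta_n=\theta_n+\omega_H(P_n,Q_n)$ are the corresponding arguments for $\hat z$ and $\hat x$, and so they also satisfy \eqref{E:floor}.

Suppose $z_n>x_n$ for all $n$. Every $P_n-Q_n$ lies in the open first quadrant, and by \eqref{E:floor} we may take all $\theta_n$ in $(0,\pi/2)$. For large $|n|$, the vector $HP_n-HQ_n$ is also in this quadrant and $\hat\theta_n-\theta_n$ is small, so $\hat\theta_n\in(0,\pi/2)$. The sequence $\lfloor\hat\theta_n/\pi\rfloor$ is nondecreasing, hence identically zero. Then \eqref{E:floor} gives $\hat\theta_n\in[0,\pi/2)$ for all $n$, and so $\hat z_n>\hat x_n$. For the converse, apply this to $H^{-1}$.
\end{proof}

\subsection{Fixed points}\label{S:fixed}

The image of a parabola $q^\alpha$ projects to a fixed point of $f_G$, so it has constant second difference. Its difference from $q^\alpha$ is bounded, and is therefore constant. Thus the image is a parabola $q^{\hat\alpha}$ of $G$, and we obtain a bijection $\alpha\mapsto\hat\alpha$ from $Z_K$ to $Z_G$. It commutes with adding one and satisfies $G(\hat\alpha)=K(\alpha)$.

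If $K(\alpha)>K(\gamma)$, then $q^\alpha-q^\gamma$ tends to $+\infty$ at both ends and has minimum $\alpha-\gamma$. Lemma~\ref{L:order} therefore gives
\begin{equation}\label{E:fixed order}
\alpha<\gamma\iff\hat\alpha<\hat\gamma\qquad\text{whenever }\alpha,\gamma\in Z_K\text{ and }K(\alpha)\neq K(\gamma).
\end{equation}

\begin{proposition}\label{P:bounded}
After a translation as in \S\ref{S:normalizing}, the difference $\delta=G-K$ lies in $W$ and satisfies $\|\delta\|=O(1)$. Moreover, $\hat\alpha-\alpha=O(k^{-1/2})$ for every $\alpha\in Z_K$.
\end{proposition}

\begin{proof}
Choose $\alpha_j\in Z_K$ within $O(k^{-1/2})$ of $p_j$, with $\alpha_{j+2d}=\alpha_j+1$, so that $K(\alpha_j)$ is $\lfloor K(p_j)\rfloor$ for even $j$ and $\lceil K(p_j)\rceil$ for odd $j$. By \eqref{E:fixed order}, the points $\hat\alpha_j$ are increasing. Since $G(\hat\alpha_j)=K(\alpha_j)$, there are points $t_j\in(\hat\alpha_j,\hat\alpha_{j+1})$, chosen periodically, at which $G'$ has sign $(-1)^{j+1}$. As $G$ has degree at most $d$, it has exactly one critical point $\hat p_j$ in each interval $(t_{j-1},t_j)$ and no others. In particular, $G$ is maximal.

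Let $j$ be even. Then $G(\hat p_j)\geq G(\hat\alpha_j)=\lfloor K(p_j)\rfloor$. If $G(\hat p_j)\geq\lfloor K(p_j)\rfloor+1$, then there is $\hat\gamma\in Z_G\cap(\hat\alpha_{j-1},\hat\alpha_{j+1})$ with $G(\hat\gamma)>K(p_j)$. By \eqref{E:fixed order}, the corresponding point $\gamma$ lies in $(\alpha_{j-1},\alpha_{j+1})$. This is impossible, because $K\leq K(p_j)$ on that interval. Odd $j$ are treated in the same way, and we conclude that $|G(\hat p_j)-K(p_j)|<1$ for all $j$.

Translate so that $\hat p_0=p_0$. Then $G/k\in\mathcal P$ and $v(G/k)=v(g)+O(1/k)$. Lemma~\ref{L:values} gives $\|G-K\|=O(1)$, and hence $\hat p_j=p_j+O(1/k)$. The point $\hat\alpha_j$ lies between $\hat p_{j-1}$ and $\hat p_{j+1}$, and $|G(\hat\alpha_j)-G(\hat p_j)|<1$. Since the critical points of $g$ are nondegenerate, $\hat\alpha_j=p_j+O(k^{-1/2})$.

Finally, let $\alpha\in Z_K\cap[p_j,p_{j+1}]$, and note that $K(\hat\alpha)=K(\alpha)+O(1)$. If $K(\alpha)$ differs from both $K(\alpha_j)$ and $K(\alpha_{j+1})$, then \eqref{E:fixed order} puts $\hat\alpha$ in $(\hat\alpha_j,\hat\alpha_{j+1})$. This is the same lap up to $O(k^{-1/2})$, and the estimate follows from nondegeneracy. Otherwise $K(\alpha)=K(\alpha_i)$ for some $i\in\{j,j+1\}$. Then $\hat\alpha\in(\hat\alpha_{i-1},\hat\alpha_{i+1})$, and both $\alpha$ and $\hat\alpha$ are within $O(k^{-1/2})$ of $p_i$.
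\end{proof}

From this point on, we use only that $K$ and $G$ are within $O(1)$ of $kg$ in $C^2$, that $H$ is normalized, and that every parabola moves by $O(k^{-1/2})$. These assumptions are symmetric in $K$ and $G$. They are also preserved by the reflection $x\mapsto-x$, which replaces $g(x)$ by $-g(-x)$ and exchanges maxima with minima.

\section{Locating orbits}\label{S:locating}

The goal of this section is the following estimate, which holds however large $H-\mathrm{id}$ may be elsewhere.

\begin{proposition}\label{P:locate}
Let $x$ be a $K$--orbit with $x_n\in\Omega_\beta$ for all $n\neq0$. Suppose that either $x_0\in\Omega_\beta$, or $x_0$ is within $O(1/k)$ of a critical point of $g$. Then $\hat x_n-x_n=O(1/k)$ whenever $x_n\in\Omega_\beta$, and in either case $\hat x_0-x_0=O(k^{-1/2})$.
\end{proposition}

\subsection{Barriers}

Set $M^+=\lfloor\max K\rfloor$ and $M^-=\lceil\min K\rceil$. A $K$--orbit $x$ is \emph{tame} if $M^-+10\leq\Delta x_n\leq M^+-10$ for all $n$, with at most one exception. The orbits in Proposition~\ref{P:locate} are tame.

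\begin{lemma}\label{L:tame}
A tame orbit moves by at most $6$.
\end{lemma}

\begin{proof}
Let $n$ be any time other than the exceptional one. Take a parabola with second difference $M^+$ and add an integer affine sequence to obtain an orbit $z$ for which $a=z-x$ satisfies
\[ 0<a_n\leq1,\qquad 3\leq a_{n+1}-a_n<4. \]
We have $\Delta a_j\geq10$ except at the exceptional time, where $\Delta a_j>-1$. Thus $a$ increases by at least $2$ at every step away from $n$, in both directions. By Lemma~\ref{L:order}, $\hat x_j<\hat z_j=z_j+O(k^{-1/2})$ for all $j$. In particular, $\hat x_j<x_j+6$ for $j=n$ and $j=n+1$. Varying $n$ gives this bound at every time, and the lower bound follows by reflection.
\end{proof}

Once the motion of two orbits is bounded, Lemma~\ref{L:order} can compare them at a single time.

\begin{lemma}[Comparison]\label{L:compare}
Let $x,z$ be $K$--orbits that move by at most $6$, and suppose $|z_n-x_n|\leq1$ for some $n$. Let $B\geq60$. Assume that $\Delta(z-x)_j\geq B$ for all $j$, except possibly at one time $j\neq n$ where $\Delta(z-x)_j\geq-B/4$. Then $z_n>x_n$ if and only if $\hat z_n>\hat x_n$.
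\end{lemma}

\begin{proof}
Adding to $z$ an integer affine sequence that vanishes at $n$ changes neither the hypotheses nor the conclusion. We may therefore assume that $a=z-x$ satisfies $B/2-1\leq a_{n+1}-a_n<B/2$, and hence $a_{n-1}-a_n>B/2$. At every step away from $n$, the sequence $a$ then increases by at least $B/4-1\geq14$. Consequently $a_j\to+\infty$, and for $j\neq n$ we have $a_j\geq13$ and $\hat z_j-\hat x_j\geq1$. Now apply Lemma~\ref{L:order}.
\end{proof}

Further barriers come from the anti-integrable construction of Aubry and Abramovici \cite{AA}.

\begin{lemma}\label{L:shadow}
Fix $\rho>0$. For large $k$ and any sequence $y_n\in\Omega_\rho$, there is a $K$--orbit $z$ with $z_n\equiv y_n+O(1/k)$ modulo $1$. Here the constants also depend on $\rho$.
\end{lemma}

\begin{proof}
Take $y_n\in[0,1)$, and choose integers $i_n$ with $\Delta i_n=\lfloor K(y_n)\rfloor$. Then $\bar y=y+i$ satisfies $|\Delta\bar y_n-K(\bar y_n)|\leq3$. On the $\rho/2$--neighborhood of $\bar y_n$ we have $|K'|\geq ck$, so $K$ has a local inverse $\kappa_n$ there. The map $z\mapsto(\kappa_n(\Delta z_n))_n$ is defined on the ball $\sup|z_n-\bar y_n|\leq1$. It sends this ball into the ball of radius $7/(ck)$, and it is $4/(ck)$--Lipschitz. Its fixed point is the required orbit.
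\end{proof}

\subsection{Proof of Proposition~\ref{P:locate}}

Choose $\gamma>0$ so that at each point of $\Omega_\beta$, the value of $g$ differs by at least $2\gamma$ from its values at both ends of the lap. Let $p_*$ be a global maximum of $g$. Choose $0<\eta<\beta/4$ so small that every lap has length less than $1-2\eta$, that $g$ varies by less than $\gamma/10$ on the $3\eta$--neighborhood of each critical point, and that
\begin{equation}\label{E:eta}
g(p\pm2\eta)<\min\{g(p+\eta),\ g(p_*+\eta^2)\}
\end{equation}
for every local maximum $p$. The last condition holds for small $\eta$ by Taylor's formula. We impose the same conditions after reflection.

Fix a time $n$ and a local maximum $p$. Lemma~\ref{L:shadow} provides a tame orbit $z$ with
\[ z_n=p+\eta+O(1/k),\qquad z_j\equiv p_*+\eta^2+O(1/k)\pmod 1\quad\text{for }j\neq n. \]
We first locate $\hat z_n$. Choose $\alpha_\pm\in Z_K$ within $O(1/k)$ of $p\pm2\eta$, and add integers to the parabolas $q^{\alpha_\pm}$ so that they take the values $\alpha_\pm$ at time $n$. By \eqref{E:eta}, the second difference of $z$ exceeds theirs by at least $ck$ at all times. Lemmas~\ref{L:tame} and~\ref{L:compare} give $\hat\alpha_-<\hat z_n\leq\hat\alpha_+$, and hence
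\begin{equation}\label{E:probe}
|\hat z_n-p|\leq3\eta.
\end{equation}

Now suppose that either $x_n\in\Omega_\beta$ and $p$ is an endpoint of its lap, or $n=0$ and $x_0$ is within $O(1/k)$ of a local minimum adjacent to $p$. By the choice of $\gamma$ and $\eta$, we have $\Delta(z-x)_j\geq\gamma k$ for $j=n$ and for all $j\neq0$. We also have $\Delta(z-x)_0\geq-\gamma k/4$. Thus Lemma~\ref{L:compare} applies with $B=\gamma k$. Together with \eqref{E:probe}, it shows that $\hat x_n$ lies on the same side of $p$ as $x_n$, up to an error of $3\eta$. By reflection, the same statement holds with maxima and minima exchanged.

It follows that if $x_n\in\Omega_\beta$, then $\hat x_n$ lies in the $3\eta$--neighborhood of the lap containing $x_n$. If $x_0$ is near the critical point $p_j$, then $\hat x_0\in[p_{j-1}-3\eta,\ p_{j+1}+3\eta]$. On the other hand, Lemma~\ref{L:tame} gives
\[ K(\hat x_n)=G(\hat x_n)+O(1)=\Delta\hat x_n+O(1)=\Delta x_n+O(1)=K(x_n)+O(1). \]
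By the choice of $\eta$, this keeps $\hat x_n$ out of the $3\eta$--neighborhoods of the two bounding critical points. In the first case we obtain $\hat x_n-x_n=O(1/k)$, since $|K'|\geq ck$ on $\Omega_{3\eta}$. In the second case we obtain $\hat x_0-p_j=O(k^{-1/2})$, since $p_j$ is nondegenerate. \qed

\section{Tangencies}\label{S:tangencies}

Set $D=2+K'$. The linearization of the orbit equation along $x$ is
\begin{equation}\label{E:Jacobi}
w_{n+1}+w_{n-1}=D(x_n)\,w_n.
\end{equation}
A solution that decays at both ends expresses a tangency between stable and unstable directions. For the standard map, such tangencies were obtained by Duarte \cite{Du} using the gap lemma of Newhouse \cite{Ne}. We give a direct proof of the version we need.

\begin{proposition}\label{P:tangency}
For every critical point $p$ of $g$, there is a $K$--orbit $x$ with $x_0=p+O(1/k)$ and $x_n\in\Omega_\beta$ for all $n\neq0$, along which \eqref{E:Jacobi} has a solution with
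\[ w_0=1,\qquad\sum_{n\neq0}|w_n|=O(1/k). \]
\end{proposition}

\subsection{The curve of tangencies}

Let $\chi\colon\R\to[0,1]$ be a smooth periodic function that equals $1$ on $\Omega_\beta$ and is supported in $\Omega_{\beta/2}$. For $|s|\leq1$, set $T(x,s)=\chi(x)/(D(x)-s)$, with value zero where $\chi$ vanishes. Then $T=O(1/k)$. It is $O(1/k)$--Lipschitz in $x$ and $O(1/k^2)$--Lipschitz in $s$.

Given $(u,r)\in\R^2$, let $x$ be the $K$--orbit with $x_0=u$ and $x_1=r$. By contraction, there is a unique sequence $\sigma_n\in[-1,1]$, $n\geq1$, with $\sigma_n=T(x_n,\sigma_{n+1})$. Write $\sigma(u,r)=\sigma_1$. Since $x_n$ is a $(Ck)^{n-1}$--Lipschitz function of $(u,r)$ in the $\ell^1$ norm, the Lipschitz constant of $\sigma$ is at most
\[ \sum_{n\geq1}\Big(\frac C{k^2}\Big)^{n-1}\frac Ck\,(Ck)^{n-1}=O(1/k). \]

Let $U=[p-C/k,\ p+C/k]$, with $C$ so large that the values of $D$ at the endpoints have opposite signs and absolute value at least $1$. On $U$ we have $D=O(1)$ and $|D'|\geq ck$. Since $x_{-1}=2u+K(u)-r$, we consider the equation
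\begin{equation}\label{E:curve}
D(u)=\sigma(u,r)+\sigma(u,\ 2u+K(u)-r),\qquad u\in U.
\end{equation}
Its right side is $O(1/k)$ and is $O(1/k)$--Lipschitz in $(u,r)$. Hence for each $r$ there is a unique solution $u(r)$, and this solution is $O(k^{-2})$--Lipschitz in $r$.

Let $x(r)$ be the orbit with $x_0(r)=u(r)$ and $x_1(r)=r$. Note that $x_{-1}(r)+r$ is also $O(k^{-2})$--Lipschitz.

\begin{lemma}\label{L:Jacobi}
If $x_n(r)\in\Omega_\beta$ for all $n\neq0$, then $x(r)$ satisfies Proposition~\ref{P:tangency}.
\end{lemma}

\begin{proof}
Set $w_0=1$ and $w_n=\sigma_1\cdots\sigma_n$ for $n\geq1$. Define $w_{-n}$ in the same way from the reversed orbit. For $n\geq1$ we have $\sigma_n(D(x_n)-\sigma_{n+1})=1$, which gives \eqref{E:Jacobi}, and likewise for $n\leq-1$. At $n=0$, equation \eqref{E:Jacobi} is \eqref{E:curve}. Finally, $|w_n|\leq(C/k)^{|n|}$.
\end{proof}

\subsection{Avoiding the critical points}

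It remains to find a suitable $r$. The \emph{distortion} of a monotone function on an interval is the ratio of the supremum to the infimum of the absolute values of its difference quotients. We write $|I|$ for the length of an interval $I$.

\begin{lemma}\label{L:distortion}
Let $J$ be an interval and $n\geq0$, and suppose $x_j(J)\subset\Omega_\beta$ for $1\leq j\leq n$. Then $x_{n+1}$ is monotone on $J$, with distortion at most $\exp(C|x_n(J)|+C/k)$. If $n\geq1$, then $|x_{n+1}(J)|\geq ck\,|x_n(J)|$. The same statements hold in negative time.
\end{lemma}

\begin{proof}
For distinct $r,r^*\in J$, set $a_j=x_j(r)-x_j(r^*)$. Then $a_0/a_1=O(k^{-2})$. For $1\leq j\leq n$, the ratio $\rho_j=a_{j+1}/a_j$ satisfies
\[ \rho_j=D(\xi_j)-a_{j-1}/a_j\qquad\text{for some }\xi_j\in x_j(J). \]
By induction $|\rho_j|\geq ck$, which proves monotonicity and expansion.

Let $\tilde\rho_j$ be the ratios for another pair of points of $J$, and set $t_j=|\rho_j-\tilde\rho_j|$. Then
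\[ t_1\leq Ck|x_1(J)|+2,\qquad t_j\leq Ck|x_j(J)|+(ck)^{-2}\,t_{j-1}\quad(j\geq2). \]
The lengths $|x_j(J)|$ grow geometrically, so $\sum_jt_j\leq Ck|x_n(J)|+C$. Since $\big|\log|\rho_j|-\log|\tilde\rho_j|\big|\leq t_j/(ck)$, the distortion bound follows. In negative time the argument is the same, because $a_{-1}=-a_1(1+O(k^{-2}))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tangency}]
We choose nested intervals, in the manner of Schmidt's game \cite{Sc}. A \emph{stage} consists of a compact interval $J$ and integers $n_+,n_-\geq0$ such that $x_j(J)\subset\Omega_\beta$ for $1\leq j\leq n_+$ and for $-n_-\leq j\leq-1$, and such that the two \emph{next images} $x_{n_++1}(J)$ and $x_{-n_--1}(J)$ have length at least $1$. We start from $J=[0,2]$ and $n_\pm=0$.

Given a stage, first shrink $J$ until the shorter next image has length exactly $1$. Call a side \emph{short} if its next image has length $L\leq\sqrt k$. By Lemma~\ref{L:distortion}, the map onto the next image has distortion at most $2$ on a short side. On either side its distortion is at most $C$, because the components of $\Omega_\beta$ have length less than $1$.

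An interval of length $L\geq1$ meets at most $6dL$ components of $\R\setminus\Omega_\beta$, each of length $2\beta$. For each short side, remove their preimages from $J$. This removes a proportion at most $48d\beta<1/2$ of $J$. Let $J'$ be a longest remaining component, and increase $n_\pm$ by one on each short side. There are two cases.

If both sides are short, we removed $O(\sqrt k)$ intervals, so $|J'|\geq c|J|/\sqrt k$. By Lemma~\ref{L:distortion}, both new next images have length at least $c\sqrt k$.

If only one side is short, then it has $L=1$, so we removed $O(1)$ intervals and $|J'|\geq c|J|$. The new next image on that side has length at least $ck$. The next image of $J'$ on the other side has length at least $c\sqrt k$.

In both cases we have a new stage. Repeating the construction, $n_++n_-\to\infty$, so by expansion the intervals shrink to a point $r$. Both $n_+$ and $n_-$ must tend to infinity, since a fixed continuous function cannot map arbitrarily small neighborhoods of $r$ onto intervals of length at least $1$. Thus $x_n(r)\in\Omega_\beta$ for all $n\neq0$, and Lemma~\ref{L:Jacobi} completes the proof.
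\end{proof}

\section{Proof of the Kick Rigidity Theorem}\label{S:proof}

We keep the normalizations of \S\ref{S:normalizing} and Proposition~\ref{P:bounded}, so that $\delta=G-K\in W$ and $\|\delta\|=O(1)$. The last ingredient is that a tangency constrains the corresponding critical value.

\begin{proposition}\label{P:critical}
For every critical point $p$ of $g$, we have $|\delta(p)|\leq Ck^{-1/2}\|\delta\|$.
\end{proposition}

\begin{proof}
By reflection we may assume that $p$ is a local maximum. Let $x$ and $w$ be given by Proposition~\ref{P:tangency}, and set $e=\hat x-x$. By Proposition~\ref{P:locate}, $e_0=O(k^{-1/2})$ and $e_n=O(1/k)$ for $n\neq0$. Subtracting the two orbit equations gives
\begin{equation}\label{E:difference}
e_{n+1}+e_{n-1}-D(\xi_n)\,e_n=\delta(\hat x_n)
\end{equation}
for some $\xi_n$ between $x_n$ and $\hat x_n$. For $n\neq0$ we have $|D(\xi_n)|\geq ck$. Hence $E=\sup_{n\neq0}|e_n|$ satisfies $ckE\leq2\max\{E,|e_0|\}+\|\delta\|$, and so
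\begin{equation}\label{E:E}
E\leq\frac Ck\big(|e_0|+\|\delta\|\big).
\end{equation}

Expanding to second order instead, we have
\[ e_{n+1}+e_{n-1}-D(x_n)\,e_n=\delta(\hat x_n)+\tfrac12K''(\zeta_n)\,e_n^2 \]
for some $\zeta_n$ between $x_n$ and $\hat x_n$. Multiply by $w_n$ and sum over $n$. Since $w$ is a summable solution of \eqref{E:Jacobi} and $e$ is bounded, the left side sums to zero. As $K''(\zeta_0)\leq-ck$, we obtain
\[ \delta(\hat x_0)\geq ck\,e_0^2-\frac Ck\big(\|\delta\|+kE^2\big). \]
By \eqref{E:E} and $\|\delta\|=O(1)$, we have $E^2\leq C(e_0^2+\|\delta\|)/k^2$. The terms in $e_0^2$ therefore have nonnegative sum, and $\delta(\hat x_0)\geq-C\|\delta\|/k$. Since $\hat x_0=p+O(k^{-1/2})$, it follows that
\[ \delta(p)\geq-Ck^{-1/2}\|\delta\|. \]
Exchanging $K$ with $G$ and $H$ with $H^{-1}$ gives the same inequality for $-\delta$.
\end{proof}

\begin{proof}[Proof of the Kick Rigidity Theorem]
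Lemma~\ref{L:values} and Proposition~\ref{P:critical} give $\|\delta\|\leq Ck^{-1/2}\|\delta\|$. For large $k$ this forces $\delta=0$.

Now let $x$ be a $K$--orbit with $x_n\in\Omega_\beta$ for all $n$. By Proposition~\ref{P:locate}, $e=\hat x-x$ is $O(1/k)$. Thus \eqref{E:difference} holds with $\delta=0$ and $|D(\xi_n)|\geq ck$ for every $n$. This gives $ck\sup|e_n|\leq2\sup|e_n|$, so $e=0$. The normalized conjugacy is therefore the identity on $\Lambda_\beta$.

The normalizations changed $G$ only by adding an integer, translating and reflecting. They changed $h$ only by the corresponding affine maps and a power of $f_K$. Undoing them proves both statements of the theorem.
\end{proof}

\section{The standard map}\label{S:standard}

\subsection{Classification}

\begin{proof}[Proof of the Standard Map Theorem]
Translation by $(1/2,0)$ conjugates $s_k$ to $s_{-k}$. Conversely, apply the Kick Rigidity Theorem with $g(x)=\sin2\pi x$ and $G(x)=l\sin2\pi x$. Equation \eqref{E:elementary} becomes
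\[ l\sin2\pi x=m+k\sin2\pi(x-c), \]
and comparing amplitudes gives $|l|=k$.
\end{proof}

When $l=k$, the last equation forces $c\in\Z$. Hence, for each $\beta>0$ and all sufficiently large $k$, every homeomorphism commuting with $s_k$ agrees on $\Lambda_\beta$ with $\pm s_k^j$ for some $j\in\Z$.

\subsection{Small parameters and questions}\label{S:questions}

For $0<k<2/\pi$, the fixed point $(1/2,0)$ of $s_k$ is elliptic with trace $2-2\pi k$. Its rotation angle is a topological invariant by a theorem of Naishul \cite{Na}, and this distinguishes these parameters from one another. Our argument needs a thick hyperbolic set, and we have not tried to estimate $k_0$. In particular, we do not know the answer to the following.

\begin{itemize}
\item[(Q1)] Does the Standard Map Theorem hold for all $k>0$?
\end{itemize}

We used only one tangency at each critical point. This suffices because a maximal polynomial is determined by its critical values. The other tangencies should impose further conditions on the kick.

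\begin{itemize}
\item[(Q2)] For large $k$, is the standard map topologically rigid among rotors with arbitrary analytic kicks?
\end{itemize}

\end{document}
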